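# Shock profiles of arbitrary strength for the hard-sphere Boltzmann equation and for hard-sphere mixtures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the hard-sphere Boltzmann equation has a positive, smooth shock profile for every Mach number greater than one. The result holds for a single gas and for mixtures with any number of species and any masses. The profile has Gaussian velocity tails and converges exponentially to the two Rankine–Hugoniot Maxwellians. Existence was previously known only for Mach numbers close to one.

## 1. Introduction

### 1.1. The theorem

Fix $N\ge1$ species, masses $m_i>0$ and cross-sections $\kappa_{ij}=\kappa_{ji}>0$. Let $d\sigma$ be the uniform probability measure on $\mathbb S^2$. For a collision between species $i$ and $j$, put $u=v-v_*$ and
$$v'=\frac{m_iv+m_jv_*+m_j|u|\sigma}{m_i+m_j},\qquad v_*'=\frac{m_iv+m_jv_*-m_i|u|\sigma}{m_i+m_j}.$$
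For $f,h:\mathbb R^3\to\mathbb R^N$ define
$$Q_i^+(f,h)=\sum_j\kappa_{ij}\iint|u|\,f_i(v')h_j(v_*')\,d\sigma\,dv_*,\qquad \nu_i[h]=\sum_j\kappa_{ij}\int|u|\,h_j(v_*)\,dv_*,$$
and set $Q_i(f,h)=Q_i^+(f,h)-f_i\nu_i[h]$ and $Q(f)=Q(f,f)$. In the frame of the shock, a profile solves
$$v_1\partial_xF=Q(F),\qquad x\in\mathbb R,\quad v=(v_1,v_\perp)\in\mathbb R^3.\tag{1}$$

A *Maxwellian* will mean a vector of the form
$$M_i(v)=n_i\Big(\frac{m_i}{2\pi T}\Big)^{3/2}e^{-m_i|v-Ue_1|^2/2T},\qquad n_i,T>0,\quad U\in\mathbb R.$$
Put $\theta=T\sum n_i/\sum m_in_i$. The sound speed is $c_s=\sqrt{5\theta/3}$.

Let $M_-$ be a Maxwellian with Mach number $\mathrm{Ma}=U_-/c_{s,-}>1$. Its Rankine–Hugoniot partner $M_+$ is given by
$$U_+=\frac{U_-}{4}\Big(1+\frac3{\mathrm{Ma}^2}\Big),\qquad n_{i,+}=n_{i,-}\frac{U_-}{U_+},\qquad \theta_+=\theta_-+\frac{U_-^2-U_+^2}{5}.$$

**Theorem.** *For every Maxwellian $M_-$ with $\mathrm{Ma}>1$, equation (1) has a solution $F\in C^\infty(\mathbb R\times\mathbb R^3;\mathbb R^N)$, invariant under rotations of $v_\perp$, with $F_i>0$ everywhere. There is $c>0$ such that, for every multi-index $\gamma$,*
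$$|\partial_{x,v}^\gamma(F-M_\pm)(x,v)|\le C_\gamma\,e^{-c|x|-c|v|^2}\qquad\text{for }\pm x\ge0 .$$

The function $F((x-st)/\varepsilon,v-se_1)$ solves $\partial_tF+v_1\partial_xF=\varepsilon^{-1}Q(F)$. Hence every admissible planar shock between constant states of the monatomic Euler equations, however strong, is a hydrodynamic limit of positive smooth Boltzmann solutions.

### 1.2. Previous work

For the Navier–Stokes equations, profiles of all strengths were constructed by Gilbarg [13]. Strong Boltzmann shocks have been studied by approximation and computation since Mott-Smith [18], but the existence theory has been perturbative:

- Nicolaenko–Thurber [19] and Caflisch–Nicolaenko [6] constructed profiles for $\mathrm{Ma}-1$ small.
- Liu–Yu [16] proved their positivity. Métivier–Zumbrun [17] and Pogan–Zumbrun [21] gave other constructions and sharper bounds.
- Weak shocks were recently constructed for the Landau equation [1], the non-cutoff Boltzmann equation [22] and binary mixtures [11].

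The existence of large-amplitude profiles is part of the "structure problem", described in [21, 24] as a fundamental open problem of the theory. To my knowledge, the theorem is new for $N=1$ at every Mach number outside the perturbative range.

The starting point for this paper is the work of Ko, Lee and Son [14] on large-amplitude solutions for mixtures on the torus. They combine a pointwise gain estimate for unequal masses, a lower bound on the nonlinear collision frequency, and relative entropy, which they assume to be small. We need versions of all three ingredients that involve no smallness.

Two other large-data results are related. Zhu [23] proved global well-posedness for a single hard-sphere gas in one space dimension. His data have finite entropy relative to one Maxwellian, which excludes shocks, and his bounds grow with time. Arkeryd and Nouri [3] constructed stationary $L^1$ solutions in a bounded slab.

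We do not prove uniqueness or stability of the profile. The proof uses the hard-sphere factor $|u|$ in an essential way.

### 1.3. Method

We solve (1) on $[-L,L]$, with inflow $M_-$ on the left and $\lambda M_-$ on the right, and let $L\to\infty$. There are three main points.

1. **Uniform bounds.** Slab solutions whose conserved fluxes are close to those of $M_-$ satisfy bounds independent of $L$ (Section 4). An anisotropic moment inequality controls large velocities. Concentration at $v_1=0$ is excluded because a large density $\rho$ forces entropy production of order $\rho\log\rho$.
2. **Pinning.** The back pressure $\lambda$ is made a function of the solution. This keeps $F(0)$ at a small but fixed distance from $M_-$, so the shock cannot escape to infinity (Section 5).
3. **Selection of the end states.** The flux of entropy relative to $M_-$ is nonpositive along the solution. Since $M_-$ is supersonic, this flux is positive at all other nearby Maxwellians. This forces the upstream state to be exactly $M_-$ (Section 6).

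## 2. Preliminaries

Integrals in velocity include the sum over species. Thus $\int\phi f=\sum_i\int\phi_if_i\,dv$, and similarly for double integrals. Products and inequalities of vectors are componentwise. *Axisymmetric* means invariant under rotations of $v_\perp$. A *Gaussian* is a function $Ce^{-c|v|^2}$. Put
$$\langle v\rangle=(1+|v|^2)^{1/2},\qquad w_i=1+m_i|v|^2,\qquad [f]_k=\max_i\|w_i^kf_i\|_\infty,\qquad \rho(f)=\int f.$$
The flux vector is $\Phi(f)=(J_1,\dots,J_N,P,E)$, where
$$J_i=\int v_1f_i\,dv,\qquad P=\int mv_1^2f,\qquad E=\int mv_1|v|^2f.$$
We also write $J=\sum m_iJ_i$. Constants may always depend on $N$, $m_i$, $\kappa_{ij}$ and $M_-$.

We use the following standard facts [5, 9, 10]. The map $(v,v_*,\sigma)\mapsto(v',v_*',u/|u|)$ preserves $|u|$ and $dv\,dv_*\,d\sigma$. Consequently
$$\int\phi\,Q(f)=\frac12\iiint\kappa|u|ff_*\,(\phi'+\phi_*'-\phi-\phi_*).\tag{2}$$
The axisymmetric collision invariants form the space $\mathcal I$ of vectors $\phi_i=a_i+b\,m_iv_1+b'm_i|v|^2$. The entropy production is
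$$D(f)=\frac14\iiint\kappa|u|\,(ff_*-f'f_*')\log\frac{ff_*}{f'f_*'}\in[0,\infty].$$
The function $(s-t)\log(s/t)$ is extended to $[0,\infty)^2$ by lower semicontinuity. It is convex and homogeneous of degree one. If $f$ is positive, integrable and axisymmetric, and $D(f)=0$, then $f$ is a Maxwellian.

Since $\sigma_1$ is uniformly distributed on $[-1,1]$, every Borel set $B\subset\mathbb R$ satisfies
$$|u|\int\big(\mathbf 1_B(v_1')+\mathbf 1_B(v_{*1}')\big)\,d\sigma\le C|B|.\tag{3}$$
Together with conservation of energy, this gives, for $f\ge0$ and a.e. $v_1$,
$$\int Q^+(f,f)\,dv_\perp\le C\rho^2,\qquad \int w\,Q^+(f,f)\,dv_\perp\le C\rho\int wf.\tag{4}$$
Such bounds on plane integrals go back to Carleman [7].

A *solution* on an interval will mean a nonnegative axisymmetric $F$, bounded by some Gaussian, such that for a.e. $v$ the function $F(\cdot,v)$ is Lipschitz and satisfies (1). Then $x\mapsto F(x)$ is continuous in $L^1$, and $\Phi(F(x))$ is constant by (2). Define the relative entropy flux
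$$\mathcal H(f)=\int v_1\Big(f\log\frac f{M_-}-f+M_-\Big).$$

**Lemma 1.** *For a solution and $x<y$,*
$$\mathcal H(F(y))+\int_x^yD(F)\le\mathcal H(F(x)).$$

*Proof.* Let $F^\varepsilon=F+\varepsilon M_-$. Then $|\log(F^\varepsilon/M_-)|\le|\log\varepsilon|+C\langle v\rangle^2$, and $|Q(F)-Q(F^\varepsilon)|$ is at most $\varepsilon$ times a Gaussian. Since $\log M_-\in\mathcal I$,
$$\frac d{dx}\mathcal H(F^\varepsilon)=\int Q(F)\log\frac{F^\varepsilon}{M_-}=-D(F^\varepsilon)+O(\varepsilon|\log\varepsilon|).$$
Integrate and let $\varepsilon\to0$, using Fatou's lemma for $D$ and dominated convergence for $\mathcal H$. ∎

We measure distance from $M_-$ by
$$d(f)=|\Phi(f)-\Phi(M_-)|+|\rho(f)-\rho(M_-)|.$$

**Lemma 2.** *(i) We have $\Phi(M_+)=\Phi(M_-)$. On $\mathcal I$, the quadratic form $\int v_1\phi^2M_-$ is positive definite and the form $\int v_1\phi^2M_+$ is nondegenerate.*

*(ii) There is $\delta\in(0,1)$ such that the following holds whenever $|\Phi-\Phi(M_-)|\le\delta$. The numbers $J_i$, $P$, $E$ and $JE-P^2$ are bounded below by a positive constant. Exactly two Maxwellians $\widetilde M_-,\widetilde M_+$ have flux $\Phi$, and*
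$$d(\widetilde M_+)>\delta,\qquad \mathcal H(\widetilde M_-)>0\ \text{ unless }\widetilde M_-=M_-.$$

*Proof.* A Maxwellian with $U>0$ has $J_i=n_iU$, $P=J(U+\theta/U)$ and $E=J(U^2+5\theta)$. Given its fluxes, it is therefore determined by a root of
$$4JU^2-5PU+E=0.$$
For $\Phi=\Phi(M_-)$ the roots are $U_->U_+>0$. The derivative of the quadratic at a root is $J(3U^2-5\theta)/U$, so $M_+$ is strictly subsonic. Also $JE-P^2=J^2\theta(3-\theta/U^2)>0$ at $M_-$.

For a Maxwellian $M$, put $\xi=v-Ue_1$ and $n=\sum n_i$. Write $\phi\in\mathcal I$ as
$$\phi_i=a_i+b\,m_i\xi_1+b'\Big(\frac{m_i|\xi|^2}{2T}-\frac32\Big).$$
Then
$$\int\phi^2M=\sum n_ia_i^2+b^2T\sum m_in_i+\tfrac32nb'^2,\qquad \int\xi_1\phi^2M=2bT\Big(\sum n_ia_i+nb'\Big).$$
Relative to the first form, the second has eigenvalues $0$ and $\pm c_s$. So $\int v_1\phi^2M$ has eigenvalues $U$ and $U\pm c_s$. This proves (i).

The roots are simple, so $\widetilde M_\pm$ exist and tend to $M_\pm$ as $\Phi\to\Phi(M_-)$. Since $\rho(M_+)>\rho(M_-)$, we have $d(\widetilde M_+)>\delta$ for small $\delta$. Finally, $\widetilde M_-=M_-e^\phi$ with $\phi\in\mathcal I$ small, and
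$$\mathcal H(\widetilde M_-)=\tfrac12\int v_1\phi^2M_-+O(\|\phi\|_{\mathcal I}^3).$$
Now apply (i). ∎

This $\delta$ is fixed from now on.

## 3. The gain term

We use Carleman's representation; see [5] for unequal masses. Put $\beta=m_j/(m_i+m_j)$. A collision of velocities $y,z$ sends the first particle uniformly to the sphere with centre $(1-\beta)y+\beta z$ and radius $\beta|y-z|$. With $p=y-v$ and $q=z-v$,
$$|(1-\beta)p+\beta q|^2-\beta^2|p-q|^2=2\beta\,(p\cdot q-\tau|p|^2),\qquad\tau=\frac{m_j-m_i}{2m_j}.$$
Hence the $j$-th summand of $Q_i^+(f,h)(v)$ equals
$$\frac{\kappa_{ij}}{4\pi\beta^2}\iint\delta_0(p\cdot q-\tau|p|^2)\,f_i(v+p)\,h_j(v+q)\,dp\,dq,\tag{5}$$
where $\delta_0$ is the Dirac mass.

For fixed $p$, the $q$-integral in (5) is over a plane, with measure $dS/|p|$. For fixed $q$, the $p$-integral is over a sphere or a plane, with measure $dS/|q|$, because $|q-2\tau p|=|q|$ there. In particular, null sets of $p$ or of $q$ do not affect (5). We use (5) as the pointwise definition of $Q^+$.

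On the support of the measure, the velocity $v_*=z+\frac{m_i}{m_j}(y-v)$ satisfies
$$w_i(y)+w_j(z)=w_i(v)+w_j(v_*).\tag{6}$$

**Lemma 3.** *(a) $\|Q^+(f,h)\|_\infty\le C(\|f\|_\infty\|h\|_\infty)^{1/3}(\|f\|_1\|h\|_1)^{2/3}$.*

*(b) Suppose $[f^n]_4$ and $[h^n]_4$ are bounded, $f^n\rightharpoonup f$ and $h^n\rightharpoonup h$ weakly, and $v_n\to v$. Then $Q^+(f^n,h^n)(v_n)\to Q^+(f,h)(v)$.*

*(c) Let $k\ge\max(4,\max_{i,j}m_i/m_j)$. Fix $i$ and $v$, put $\mathsf w=w_i(v)$, and set $f_j^\sharp=f_j\mathbf 1_{\{w_j>\mathsf w/4k\}}$. For $f,h\ge0$,*
$$\mathsf w^kQ_i^+(f,h)(v)\le\frac Ck\langle v\rangle\big(\|f\|_1[h^\sharp]_k+\|h\|_1[f^\sharp]_k\big)+\mathsf w^kQ_i^+(f^\sharp,h^\sharp)(v),$$
*with $C$ independent of $k$. Moreover,*
$$\|f^\sharp\|_\infty\le C_k[f]_k\mathsf w^{-k},\qquad\|f^\sharp\|_1\le C_k[f]_k\mathsf w^{3/2-k}.\tag{7}$$

Part (a) rests on a Radon transform bound of Oberlin–Stein type [20]. Part (b) is a form of Lions' compactness [15]. The splitting in (c) follows Carleman [7] and Arkeryd [2]; see also [23].

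*Proof.* (a) By translation invariance, take $v=0$. By approximation, we may take $h$ smooth and rapidly decreasing. The Fourier slice formula bounds the integral of $h_j$ over any plane with unit normal $\omega$ by $CR(\omega)$, where $R(\omega)=\int_{\mathbb R}|\hat h(s\omega)|\,ds$. Polar coordinates in $p$ give
$$|Q^+(f,h)(0)|\le C\int_{\mathbb S^2}a(\omega)R(\omega)\,d\omega,\qquad a(\omega)=\int_0^\infty|f(r\omega)|\,r\,dr.\tag{8}$$
Splitting the last integral at an optimal radius gives $a^{3/2}\le C\|f\|_\infty^{1/2}\int|f(r\omega)|r^2dr$. Hence $\|a\|_{3/2}\le C\|f\|_\infty^{1/3}\|f\|_1^{2/3}$.

Let $B(\omega)=\int s^2|\hat h(s\omega)|^2ds$, so that $\int B\,d\omega=C\|h\|_2^2$. For every $S>0$,
$$R(\omega)\le2S\sup_{|\xi|\le S}|\hat h(\xi)|+CS^{-1/2}B(\omega)^{1/2}.\tag{9}$$
Optimizing in $S$ gives $R^3\le C\|h\|_1B$. Thus $\|R\|_3^3\le C\|h\|_1^2\|h\|_\infty$, and Hölder's inequality proves (a).

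(b) After translating the functions, we may take $v_n=v=0$. Plane integrals of $h$ are bounded and $|p|^{-1}w^{-4}$ is integrable. So weak convergence gives $Q^+(f^n-f,h)(0)\to0$.

For $Q^+(f^n,h^n-h)(0)$ use (8) and (9). The functions $a$ are uniformly bounded, and $\hat h^n\to\hat h$ locally uniformly. The upper limit of the absolute value is therefore at most $CS^{-1/2}$, for every $S$.

(c) The bounds (7) are immediate. Call $y$ slow if $w_i(y)\le\mathsf w/4k$, and $z$ slow if $w_j(z)\le\mathsf w/4k$. By (6) they cannot both be slow. If one is slow, the weight of the other is at least $(1-\frac1{4k})(\mathsf w+m_j|v_*|^2)$. The $(-k)$-th power of that weight is then at most $2(\mathsf w+m_j|v_*|^2)^{-k}$.

Fix the slow velocity $\zeta$ and integrate first in the other velocity. The condition on $k$ gives $w_i(\zeta)\le\mathsf w/4$, so $|\zeta-v|\ge c\,\mathsf w^{1/2}$. The velocity $v_*$ runs over a plane or sphere $\Sigma$, with a constant Jacobian. Since $\Sigma\cap\{|v_*|\le r\}$ has area at most $4\pi r^2$,
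$$\int_\Sigma(\mathsf w+m_j|v_*|^2)^{-k}dS\le8\pi\int_0^\infty(\mathsf w+m_jr^2)^{-k}\,r\,dr\le\frac Ck\,\mathsf w^{1-k}.$$
Multiplying by $|\zeta-v|^{-1}$ and integrating in $\zeta$ proves (c). ∎

The next lemma provides a Gaussian barrier, in the spirit of [12].

**Lemma 4.** *Given $A,\Lambda\ge1$, there is $W=Kw^{-k}e^{-\alpha w}$, with $\alpha>0$ and $W\ge\Lambda M_-$, such that*
$$0\le f\le W\ \text{ and }\int wf\le A\quad\Longrightarrow\quad Q^+(f,f)\le\frac{\langle v\rangle}{A}\,W.$$

*Proof.* First let $g\ge0$ satisfy $[g]_k\le K$ and $\int wg\le A+1$. Besides (7), we have $\|g^\sharp\|_1\le C_{k,A}\mathsf w^{-1}$. Lemma 3(a) gives
$$\mathsf w^kQ_i^+(g^\sharp,g^\sharp)\le C_k\mathsf w^{k/3}K^{2/3}\|g^\sharp\|_1^{4/3}\le C_{k,A}\min\big(K\mathsf w^{-1/2},\ K^{2/3}\mathsf w^{k/3}\big).$$
For the first entry of the minimum, we applied (7) to a factor $\|g^\sharp\|_1^{1/3}$.

Choose $k$ so large that the first term in Lemma 3(c) is at most $K\langle v\rangle/2A$. For all large $K$, the last display is at most $K/2A$, uniformly in $\mathsf w$. Then
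$$w^kQ^+(g,g)\le K\langle v\rangle/A.$$
Fix such a $K$ for which also $Kw^{-k}e^{-w/4T_-}\ge\Lambda M_-$.

Now choose $\alpha\in(0,1/4T_-]$ with $K\int w^{1-k}(1-e^{-\alpha w})\le1$. For $f$ as in the statement, $g=e^{\alpha w}f$ satisfies $[g]_k\le K$ and $\int wg\le A+1$. By (6), $e^{\alpha w}Q^+(f,f)\le Q^+(g,g)$, and the claim follows. ∎

## 4. Estimates independent of the slab length

Write $\mu_s=\int|v|^sf$. The fluxes control $\int v_1^2f$, but they do not control the transverse energy, so the usual Povzner inequality does not close. We repair this by giving extra weight to velocities almost perpendicular to $e_1$.

**Lemma 5.** *There is a weight $\psi$ with $c|v|^3\le\psi_i\le C|v|^3$ such that, for every axisymmetric $f\ge0$ bounded by a Gaussian,*
$$\int\psi\,Q(f)\le-c\,\rho\mu_4+CP^2.$$

*Proof.* Let $\ell_i=(m_i|v|^2)^{3/2}$. The function
$$|u|\int(\ell'+\ell_*'-\ell-\ell_*)\,d\sigma$$
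is continuous and homogeneous of degree four in $(v,v_*)$. It is strictly negative when exactly one of $v,v_*$ vanishes, since almost every collision then splits the energy into two positive parts. By compactness it is at most $-c(|v|^4+|v_*|^4)+C|v|^2|v_*|^2$. Thus (2) gives
$$\int\ell\,Q(f)\le-c\rho\mu_4+C\mu_2^2.$$

For $0<\eta\le\frac12$, let $\Gamma=\{|v_1|\le\eta|v|\}$ and $\mu_4^\Gamma=\int_\Gamma|v|^4f$. Using Cauchy–Schwarz on $\Gamma$ and $|v|\le|v_1|/\eta$ off $\Gamma$, we get
$$\int\ell\,Q(f)\le-c\rho\mu_4+C\rho\mu_4^\Gamma+C\eta^{-4}P^2.\tag{10}$$

If $v'\in\Gamma$, then $|v_1'|\le C\eta(|v|+|v_*|)$. So (3) gives $\int_\Gamma\ell\,Q^+(f,f)\le C\eta\rho\mu_4$. By axisymmetry and Jensen's inequality, $\nu_i[f]\ge c\rho|v_\perp|$, which is at least $c\rho|v|$ on $\Gamma$. Therefore
$$\int_\Gamma\ell\,Q(f)\le C\eta\rho\mu_4-c\rho\mu_4^\Gamma.\tag{11}$$
The constants in (10) and (11) do not depend on $\eta$. Take $\psi=\ell\,(1+\Theta\mathbf 1_\Gamma)$, with first $\Theta$ large and then $\eta$ small. ∎

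On a slab $[a,b]$ we impose
$$F(a,v)=M_-(v)\quad(v_1>0),\qquad F(b,v)=\lambda M_-(v)\quad(v_1<0).\tag{12}$$
The relative entropy density is nonnegative. So these conditions give $\mathcal H(F(a))\le0$ and $\mathcal H(F(b))\ge-C(\lambda\log\lambda-\lambda+1)$. By Lemma 1,
$$\mathcal H(F(x))\le0,\qquad\int_a^bD(F)\le C(\lambda\log\lambda-\lambda+1).\tag{13}$$
In particular, **if $\lambda=1$ then $F\equiv M_-$**, because $D(F)=0$ implies $Q(F)=0$.

**Proposition 6.** *For each $\Lambda\ge1$ there is $A\ge1$ with the following property. Let $F$ be a solution on any slab $[a,b]$ satisfying (12), with $1\le\lambda\le\Lambda$ and $|\Phi(F)-\Phi(M_-)|\le\delta$. Then, for all $x,v,i$,*
$$\int wF(x)\le A,\qquad\nu_i[F](x,v)\ge\langle v\rangle/A.\tag{14}$$

*Proof.* Constants may depend on $\Lambda$. They depend neither on the slab nor on the Gaussian that bounds $F$.

**Step 1: integrated moments.** By Cauchy–Schwarz, $J^2\le C\rho P$ and $E^2\le CP\mu_4$. Hence $\rho\ge c$ and $\mu_4\ge c$ at every $x$.

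Let $\Psi=\int v_1\psi F$. Then $|\Psi|\le C\mu_4\le C\rho\mu_4$, and Lemma 5 gives
$$\Psi'\le-c\rho\mu_4+C\le-c'|\Psi|+C.$$
So $\Psi$ is decreasing wherever $|\Psi|>C/c'$. It follows that
$$\min\big(\Psi(b),-C/c'\big)\le\Psi(x)\le\max\big(\Psi(a),C/c'\big).$$
By (12), $\Psi(a)$ is bounded above and $\Psi(b)$ is bounded below. Hence $|\Psi|\le C$. Integrating the differential inequality, we obtain
$$\int_I(\rho\mu_4+\rho+\mu_4)\,dx\le C\qquad\text{for all intervals }I\subset[a,b]\text{ with }|I|\le1.\tag{15}$$

**Step 2: absolute fluxes.** We show that
$$Z(x):=\int|v_1|\langle v\rangle^3F\le C_0.\tag{16}$$
Let $\mathcal N=\iint\kappa|u|FF_*$. We use the entropy production to recover $|u|$ from $|u_1|$, an idea of Cercignani [8] also used in [23]. We have
$$s\le2t+C(s-t)\log(s/t)\qquad(s,t\ge0).$$
Apply this with $s=FF_*$ and $t=F'F_*'$, and integrate against $\kappa|u|\mathbf 1_{\{|u_1|\le|u|/4\}}$. In the term containing $t$, the collisional change of variables turns the indicator into $\mathbf 1_{\{|\sigma_1|\le1/4\}}$, whose mean is $\frac14$. So the part of $\mathcal N$ with $|u_1|\le|u|/4$ is at most $\mathcal N/2+CD$. The remaining part is at most $C\iint|u_1|FF_*\le C\rho Z$. Therefore $\mathcal N\le C(\rho Z+D)$, and
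$$|Z'|\le\int\langle v\rangle^3|Q(F)|\le C(\mathcal N+\rho\mu_4)\le C\rho Z+C(D+\rho\mu_4).$$

At the left wall,
$$\int|v_1|(1+\psi)F(a)=2\int_{v_1>0}v_1(1+\psi)M_--\sum_iJ_i-\Psi(a)\le C,$$
so $Z(a)\le C$. By (15), every unit interval in the slab contains a point where $Z\le C(\rho+\mu_4)\le C$. Thus every $x$ is within distance one of a point where $Z\le C$. Gronwall's inequality, (13) and (15) now give (16).

**Step 3: the collision frequency.** By axisymmetry and the lower bound on $JE-P^2$,
$$\sum_jm_j\int v_{*1}|v_*-v|^2F_j(x,v_*)\,dv_*=E-2Pv_1+J|v|^2\ge c\langle v\rangle^2.$$
By (16), the region $|v_*-v|\le r_0$ contributes at most $Cr_0^2$ in absolute value, and the region $|v_*|\ge R$ at most $C\langle v\rangle^2/R$. Fix $r_0$ small and $R$ large. On the remaining region, $|v_{*1}||v_*-v|\le C\langle v\rangle$. Hence
$$\int_{|v_*-v|\ge r_0}|v_*-v|\,F(x,v_*)\,dv_*\ge c\langle v\rangle.\tag{17}$$
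In particular $\nu_i[F]\ge\nu_0\langle v\rangle$ for a constant $\nu_0>0$.

**Step 4: high density produces entropy.** Consider the set of collisions $\Omega=\{|v_1'|\ge r_1,\ |v_{*1}'|\ge r_1\}$, and put
$$\Pi=\iiint_\Omega\kappa|u|FF_*,\qquad\Pi'=\iiint_\Omega\kappa|u|F'F_*'.$$
Fix $r_1$ to be a small multiple of $r_0$. Then (3) and (17) give
$$\Pi\ge c\iint(|u|-Cr_1)_+FF_*\ge c\rho.$$
The collisional change of variables and (16) give
$$\Pi'=\iint_{|v_1|,|v_{*1}|\ge r_1}\kappa|u|FF_*\le CZ^2/r_1^2\le C.$$
By convexity and homogeneity, $4D\ge(\Pi-\Pi')\log(\Pi/\Pi')$. Thus $D\ge c\rho\log\rho$ wherever $\rho$ exceeds a fixed constant. By (13), for all large $s$,
$$\int_{\{\rho>s\}}\rho\,dx\le\frac C{\log s}.\tag{18}$$

**Step 5: the density.** Integrate (1) from the inflow boundary, using Step 3. For $v_1\ne0$,
$$F(x,v)\le\Lambda M_-(v)+\frac1{|v_1|}\int_a^be^{-\nu_0|x-y|/|v_1|}\,Q^+(F,F)(y,v)\,dy.\tag{19}$$
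Let $\bar\rho=\rho(x_0)$ be the maximum of $\rho$, which we may assume to be large. Put $r=2C_0/\bar\rho$. By (16), at least half of the density at $x_0$ lies in $\{|v_1|\le r\}$. Integrate (19) over this set and use (4):
$$\frac{\bar\rho}2\le Cr+C\int_a^b\rho(y)^2\,\mathcal E\Big(\frac{\nu_0|x_0-y|}r\Big)dy,\qquad\mathcal E(t)=\int_0^1e^{-t/s}\,\frac{ds}s.$$
By Minkowski's inequality, $\mathcal E\in L^1\cap L^2(0,\infty)$. The set $\{\rho\le\sqrt{\bar\rho}\}$ contributes at most $C\bar\rho r\le C$. By Cauchy–Schwarz and (18), its complement contributes at most
$$C\Big(\frac{\bar\rho^{\,3}}{\log\bar\rho}\Big)^{1/2}r^{1/2}\le\frac{C\bar\rho}{\sqrt{\log\bar\rho}}.$$
So $\bar\rho\le C+C\bar\rho/\sqrt{\log\bar\rho}$, which bounds $\bar\rho$.

**Step 6: the energy.** Let $X=\max_x\int wF$. By (19), (4) and Step 5, $\int wF\,dv_\perp\le C(1+X)$. Splitting at $|v_1|=r$ and using (16) gives
$$X\le Cr(1+X)+C/r\qquad\text{for every }r>0.$$
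A small fixed $r$ gives $X\le C$. ∎

## 5. A slab problem with a pinned centre

**Proposition 7.** *There are a constant $A$ and a function $W$, bounded by a Gaussian, such that for every $L>0$ equation (1) has a solution on $[-L,L]$ with*
$$F\le W,\quad\nu[F]\ge\frac{\langle v\rangle}A,\quad\int D(F)\,dx\le A,\quad\mathcal H(F(x))\le0,\quad\frac\delta2\le d(F(0))\le\delta.\tag{20}$$

*Proof.* Put
$$p_0=\int_{v_1<0}mv_1^2M_-,\qquad\Lambda=\frac{2(P(M_-)+1)}{p_0}.$$
Take $A$ from Proposition 6. Enlarge it so that it bounds the right side of the second inequality in (13) for $1\le\lambda\le\Lambda$, and so that (14) holds for every function between $M_-$ and $\Lambda M_-$. Take $W$ from Lemma 4, applied with $2A$ and $\Lambda$. Choose $C_1$ with $\nu[W]\le C_1\langle v\rangle$.

**The convex set.** Let $\mathcal K$ consist of the axisymmetric $F$ on $[-L,L]\times\mathbb R^3$ with
$$0\le F\le W,\qquad|v_1\partial_xF|\le C_1\langle v\rangle W.$$
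It is nonempty and convex. In the weak topology of $L^2$ it is compact and metrizable. Its elements satisfy
$$|F(x,v)-F(y,v)|\le W\min\big(1,\ C_1\langle v\rangle|x-y|/|v_1|\big),$$
so they are equicontinuous from $[-L,L]$ to $L^1_v$.

Consequently, if $F^n\to F$ in $\mathcal K$ and $x_n\to x$, then $F^n(x_n)\rightharpoonup F(x)$. So velocity moments converge uniformly in $x$. Also $\nu[F^n]$ and, by Lemma 3(b), $Q^+(F^n,F^n)$ converge locally uniformly in $(x,v)$. The convergence of $\nu[F^n]/\langle v\rangle$ is uniform, because
$$\nu_i[F]/\langle v\rangle=\sum_j\kappa_{ij}\int F_j\,dv+O(\langle v\rangle^{-1})$$
uniformly on $\mathcal K$.

**The map.** Define
$$\Xi(F)=\max\Big\{\sup_x\int wF,\ \sup_{i,x,v}\frac{\langle v\rangle}{\nu_i[F]}\Big\}\in(0,\infty],$$
$$\chi(F)=\min\big\{1,\ (2-\Xi(F)/A)_+\big\},\qquad\lambda(F)=\max\big\{1,\ \Lambda\,(1-d(F(0))/\delta)\big\}.$$
By the previous paragraph, $\chi:\mathcal K\to[0,1]$ and $\lambda:\mathcal K\to[1,\Lambda]$ are continuous. Let $\mathcal TF=\widetilde F$ solve the linear ordinary differential equations
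$$v_1\partial_x\widetilde F=\chi(F)\big(Q^+(F,F)-\nu[F]\widetilde F\big),$$
with the boundary conditions (12) and $\lambda=\lambda(F)$.

If $\chi(F)=0$, then $\widetilde F$ equals its inflow data and lies in $\mathcal K$. If $\chi(F)>0$, then $\Xi(F)<2A$, and Lemma 4 gives $Q^+(F,F)\le\nu[F]W$. The inflow data are at most $W$, so $0\le\widetilde F\le W$ and $|v_1\partial_x\widetilde F|\le\nu[F]W$. Thus $\mathcal T$ maps $\mathcal K$ into itself.

If $F^n\to F$ in $\mathcal K$, the explicit solution formula shows that $\mathcal TF^n\to\mathcal TF$ pointwise for $v_1\ne0$, and hence in $L^2$. The Schauder–Tychonoff theorem gives a fixed point $F$. It satisfies $v_1\partial_xF=\chi Q(F)$, so its fluxes are constant. If $\chi>0$, then $F(x/\chi,v)$ is a solution of (1) and (12) on $[-\chi L,\chi L]$.

**The centre is pinned.** Suppose $d(F(0))\ge\delta$. Then $\lambda=1$, so $F\equiv M_-$: this follows from (13) if $\chi>0$ and is immediate if $\chi=0$. But then $d(F(0))=0$, a contradiction. Hence $d(F(0))<\delta$.

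Evaluating the momentum flux at $x=L$ now gives
$$\lambda p_0\le P(F)\le P(M_-)+1.$$
So $\lambda\le\Lambda/2$, and the definition of $\lambda$ yields $d(F(0))\ge\delta/2$.

**The cutoff is inactive.** If $\chi=0$, then $M_-\le F\le\Lambda M_-$, so $\Xi(F)\le A$ and $\chi=1$, a contradiction. Hence $\chi>0$, and Proposition 6 applies to the rescaled solution. It gives $\Xi(F)\le A$, so $\chi=1$. The remaining assertions in (20) follow from (13). ∎

## 6. The profile

If $v_1\partial_xh+\nu h=S$, then along any backward segment contained in the domain,
$$h(x,v)=e^{-I(t)}h(x-tv_1,v)+\int_0^te^{-I(s)}S(x-sv_1,v)\,ds,\qquad I(s)=\int_0^s\nu(x-s'v_1,v)\,ds'.\tag{21}$$
When $\nu\ge\langle v\rangle/A$, we have $e^{-I(t)}\le e^{-t\langle v\rangle/A}$. The integral term is then at most $A\langle v\rangle^{-1}$ times the supremum of $|S|$ on the segment.

**Lemma 8.** *Let $F^n$ be solutions on intervals exhausting $\mathbb R$, with $F^n\le W$ and $\nu[F^n]\ge\langle v\rangle/A$. Outside a null set of velocities, a subsequence converges locally uniformly to a continuous solution $F$ on $\mathbb R$. If $J_i(F)>0$, then $F_i>0$ everywhere.*

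*Proof.* As in Section 5, the $F^n$ are equicontinuous into $L^1_v$. Along a subsequence, $F^n(x_n)\rightharpoonup F(x)$ whenever $x_n\to x$. Then $\nu[F^n]$ and $Q^+(F^n,F^n)$ converge locally uniformly to the continuous functions $\nu[F]$ and $Q^+(F,F)$.

In (21), let $n\to\infty$ and then $t\to\infty$. This gives the asserted convergence and the formula
$$F(x,v)=\int_0^\infty e^{-I(s)}\,Q^+(F,F)(x-sv_1,v)\,ds.$$
So $F$ is a continuous solution, and $F_i>0$ wherever $Q_i^+(F,F)>0$.

For positivity we use Carleman's spreading argument. Fix $x$. If $J_i>0$, then $F_i(x,\cdot)$ is positive on some ball $B(v_0,r)$. For $|v-v_0|<\sqrt2\,r$, this ball contains points $y,z\ne v$ with $(y-v)\perp(z-v)$. By (5) with $j=i$, we get $Q_i^+(F,F)(x,v)>0$. Thus $F_i(x,\cdot)>0$ on $B(v_0,\sqrt2\,r)$, and we iterate. ∎

Apply Lemma 8 to the solutions of Proposition 7 as $L\to\infty$. By dominated convergence and Fatou's lemma, the limit $F$ satisfies (20) on $\mathbb R$. It is continuous and positive. Let $\widetilde M_\pm$ be the two Maxwellians with flux $\Phi(F)$, as in Lemma 2.

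**The limits at infinity exist.** Let $|x_n|\to\infty$. By Lemma 8, a subsequence of $F(x_n+\cdot)$ converges to a positive continuous solution $F^\infty$ with the same fluxes. Since $\int_{\mathbb R}D(F)<\infty$, Fatou's lemma gives $D(F^\infty)=0$ almost everywhere. Hence $F^\infty(x)\in\{\widetilde M_-,\widetilde M_+\}$ for almost every $x$, and by continuity for every $x$.

The curve $x\mapsto F(x)\in L^1$ is therefore continuous and precompact, and its only possible limit points at infinity are $\widetilde M_\pm$. The set of limit points at each end is connected. So the limits $F(\pm\infty)$ exist and belong to $\{\widetilde M_-,\widetilde M_+\}$. By Lemma 8 and $F\le W$, the convergence holds in every norm $[\,\cdot\,]_k$.

**The entropy production is not zero.** Suppose $\int D(F)=0$. Then $F$ is identically $\widetilde M_+$ or identically $\widetilde M_-$. The first case contradicts $d(F(0))\le\delta$. In the second case, $\mathcal H(F)\le0$ forces $\widetilde M_-=M_-$, which contradicts $d(F(0))\ge\delta/2$.

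**The end states.** Lemma 1 now gives
$$\mathcal H(F(+\infty))<\mathcal H(F(-\infty))\le0.$$
The two limits are different, so one of them is $\widetilde M_-$. By Lemma 2, $\widetilde M_-=M_-$. Hence $\Phi(F)=\Phi(M_-)$ and $\widetilde M_+=M_+$. Since $\mathcal H(M_-)=0$, the strict inequality excludes $F(+\infty)=M_-$. Therefore
$$F(-\infty)=M_-,\qquad F(+\infty)=M_+.$$

We have constructed a positive continuous shock profile with Gaussian tails.

## 7. Exponential convergence and smoothness

Let $M$ be either of $M_\pm$, with velocity $U$ and temperature $T$. Put $\mathfrak e_i=m_i|v-Ue_1|^2/2T$. Note that $\nu[M]\ge\langle v\rangle/A$. Choose a Gaussian $G$ that dominates $e^{3\mathfrak e/4}M$, for both choices of $M$, and all translates of $W$ by vectors of length at most one.

Lemma 3(a), (c) and the rapid decay of $G$ give
$$w^k\Big(Q^+(|h|,G)+Q^+(G,|h|)+G\,\nu[|h|]\Big)\le\Big(\frac Ck\langle v\rangle+C_k\Big)[h]_k,\tag{22}$$
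with $C$ independent of $k$. Indeed, $\langle v\rangle[G^\sharp]_k\le C_k$, and by (7) the terms with two factors $\sharp$ are at most $C_kw^{2-k}[h]_k$.

From now on $k$ is large, and $R=R(k)$ is chosen so that
$$\frac Ck\langle v\rangle+C_k\le\frac{\langle v\rangle}{4A}\qquad\text{for }|v|\ge R.\tag{23}$$
For $0\le f,g\le G$, define
$$S_{f,g}h=Q^+(h,f)+Q^+(g,h)-g\,\nu[h].$$
Then $w^k|S_{f,g}h|$ is bounded by (22).

**Lemma 9.** *Let $h$ be continuous and axisymmetric on $\mathbb R\times\mathbb R^3$, with $\sup_x[h(x)]_k<\infty$. If $\Phi(h)=0$ and*
$$v_1\partial_xh+\nu[M]h=S_{M,M}h,$$
*then $h=0$.*

*Proof.* We first improve the decay in $v$. Put $H=\sup_x|h|$ and $\zeta_n=\exp(\frac34\min(\mathfrak e,n))$. Since $\mathfrak e$ is a nonnegative collision invariant, $\zeta_n\le\zeta_n'\zeta_{n*}'$. Letting $t\to\infty$ in (21), we obtain
$$\frac{\langle v\rangle}A\,\zeta_nH\le Q^+(\zeta_nH,G)+Q^+(G,\zeta_nH)+G\,\nu[\zeta_nH].$$
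By (22) and (23), $w^k\zeta_nH\le\frac14[\zeta_nH]_k$ for $|v|\ge R$. For $|v|\le R$, the function $w^k\zeta_nH$ is bounded independently of $n$. So $[\zeta_nH]_k$ is bounded in $n$. Hence
$$|h|\le Ce^{-3\mathfrak e/4},\qquad|S_{M,M}h|\le C\langle v\rangle e^{-3\mathfrak e/4}.\tag{24}$$

The function $Y(x)=\frac12\int v_1h^2/M$ is therefore bounded. It satisfies $Y'=-\mathcal D(h)$, where, with $\phi=h/M$,
$$\mathcal D(h)=\int\frac{\nu[M]h^2-h\,S_{M,M}h}M=\frac14\iiint\kappa|u|MM_*\,(\phi'+\phi_*'-\phi-\phi_*)^2.$$
An axisymmetric function of $v$ with $\mathcal D=0$ has the form $M\phi$ with $\phi\in\mathcal I$. If its fluxes also vanish, it is zero by Lemma 2(i).

Since $\int\mathcal D(h)\,dx<\infty$, there are sequences $x_n\to+\infty$ and $x_n\to-\infty$ along which $\mathcal D(h(x_n))\to0$. Along either one, weak lower semicontinuity of $\mathcal D$ and the last observation give $h(x_n)\rightharpoonup0$. Lemma 3(b), (24) and dominated convergence then give $\int h\,S_{M,M}h/M\to0$. Hence $\int\nu[M]h^2/M\to0$, and $Y(x_n)\to0$.

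As $Y$ is monotone, it vanishes identically. So $\mathcal D(h)=0$, and $h=0$. ∎

### Exponential convergence

We treat $x\to+\infty$, with $M=M_+$. The other end is handled in the same way. The difference $h=F-M$ has zero fluxes and satisfies
$$v_1\partial_xh+\nu[F]h=S_{F,M}h.$$
Let $\omega(x)=\sup_{y\ge x}[h(y)]_k$, which tends to zero. We claim that for some $n$,
$$\omega(x+n)\le\tfrac12\omega(x)\qquad\text{for all }x\ge n.\tag{25}$$

Otherwise there are $x_n\ge n$ and $y_n\ge x_n+n$ such that the functions $h^n=h(y_n+\cdot)/\omega(x_n)$ satisfy
$$[h^n(x)]_k\le1\ \text{ for }x\ge-n,\qquad[h^n(0)]_k>\tfrac12.$$
By (22), $|v_1\partial_xh^n|\le C\langle v\rangle w^{-k}$ for $x\ge-n$. Also $F(y_n+\cdot)\to M$. The compactness argument of Lemma 8 therefore applies. A subsequence of $h^n$ converges locally uniformly to a function satisfying the hypotheses of Lemma 9, so the limit is zero. In particular $h^n(0,v)\to0$ uniformly for $|v|\le R$.

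For $|v|\ge R$, use (21) with $t=n/\langle v\rangle$, together with (22) and (23). This gives
$$w^k|h^n(0,v)|\le e^{-n/A}+\tfrac14.$$
These two bounds contradict $[h^n(0)]_k>\frac12$, which proves (25).

So $\omega$ decays exponentially. Taking the geometric mean with the Gaussian bound on $h$, we get
$$|F-M_\pm|\le Ce^{-c|x|-c|v|^2}\qquad(\pm x\ge0).\tag{26}$$

### Smoothness

Uniformly in $0\le f,g\le G$, we have
$$w^k|S_{f,g}h|\le\frac{\langle v\rangle}A\Big(\frac14[h]_k+C_k\|h\|_{H^{-1}_v}\Big).\tag{27}$$
For $|v|\ge R$ this follows from (22) and (23). If it failed for $|v|\le R$, there would be sequences with $[h^n]_k=1$, $h^n\to0$ in $H^{-1}$, $|v_n|\le R$ and $|S_{f^n,g^n}h^n(v_n)|\ge c$. After extracting limits of $f^n$, $g^n$ and $v_n$, this contradicts Lemma 3(b).

Let $\mathcal S$ be the space of functions $g$ for which $\operatorname{ess\,sup}_x[g(x)]_k$ is finite for every $k$. The bilinear map $Q$ is bounded on $\mathcal S$ and commutes with translations in $x$ and $v$. We show that every derivative of $F$ lies in $\mathcal S$. The induction is on the total order and, within each order, on the number of $v$-derivatives.

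Let $g=\partial^\gamma F$ be known to lie in $\mathcal S$. Let $h$ be a difference quotient of $g$ in one variable, with step at most one, and let $\widetilde F$ be the corresponding translate of $F$. The Leibniz rule gives
$$v_1\partial_xh+\nu[F]h=S_{F,\widetilde F}\,h+\mathcal R.$$
The remainder $\mathcal R$ is bounded in $\mathcal S$, uniformly in the step, by the induction hypothesis. Its collision terms involve derivatives of order at most $|\gamma|$. Its transport commutators have order $|\gamma|+1$, but one $v$-derivative fewer than $h$. By (21) and (27),
$$\sup_x[h]_k\le C_k\Big(1+\sup_x\|h\|_{H_v^{-1}}\Big).$$

For a difference quotient in $v$, we have $\|h\|_{H_v^{-1}}\le C\|g\|_{L^2_v}$. For a difference quotient in $x$, the equation for $g$ shows that $v_1h$ is bounded in $\mathcal S$. Splitting at $|v_1|=r$ then gives
$$\|h\|_{L^2_v}\le Cr^{1/2}[h]_k+C/r,$$
and the first term is absorbed when $r$ is small. In both cases $h$ is bounded in $\mathcal S$, uniformly in the step. This completes the induction.

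Thus $F$ is smooth and all its derivatives are bounded. On unit balls in $(x,v)$, apply the interpolation inequality
$$\|\partial^\gamma h\|_\infty\le C_\gamma\|h\|_\infty^{1/2}\|h\|_{C^{2|\gamma|}}^{1/2}$$
to $h=F-M_\pm$, and use (26). This gives the stated bounds on all derivatives and completes the proof of the theorem. ∎

## References

1. D. Albritton, J. Bedrossian, M. Novack, *Kinetic shock profiles for the Landau equation*, arXiv:2402.01581.
2. L. Arkeryd, *$L^\infty$ estimates for the space-homogeneous Boltzmann equation*, J. Stat. Phys. 31 (1983).
3. L. Arkeryd, A. Nouri, *$L^1$ solutions to the stationary Boltzmann equation in a slab*, Ann. Fac. Sci. Toulouse Math. 9 (2000).
4. T. H. Gronwall, *Note on the derivatives with respect to a parameter of the solutions of a system of differential equations*, Ann. of Math. 20 (1919).
5. M. Briant, E. S. Daus, *The Boltzmann equation for a multi-species mixture close to global equilibrium*, Arch. Ration. Mech. Anal. 222 (2016).
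6. R. E. Caflisch, B. Nicolaenko, *Shock profile solutions of the Boltzmann equation*, Comm. Math. Phys. 86 (1982).
7. T. Carleman, *Problèmes mathématiques dans la théorie cinétique des gaz*, Almqvist & Wiksell, 1957.
8. C. Cercignani, *A remarkable estimate for the solutions of the Boltzmann equation*, Appl. Math. Lett. 5 (1992).
9. C. Cercignani, R. Illner, M. Pulvirenti, *The Mathematical Theory of Dilute Gases*, Springer, 1994.
10. L. Desvillettes, R. Monaco, F. Salvarani, *A kinetic model allowing to obtain the energy law of polytropic gases in the presence of chemical reactions*, Eur. J. Mech. B Fluids 24 (2005).
11. R. Duan, Z. Li, Z. Zhang, *Shock profiles for the cutoff Boltzmann equation of a binary gas mixture*, arXiv:2608.23056.
12. I. M. Gamba, V. Panferov, C. Villani, *Upper Maxwellian bounds for the spatially homogeneous Boltzmann equation*, Arch. Ration. Mech. Anal. 194 (2009).
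13. D. Gilbarg, *The existence and limit behavior of the one-dimensional shock layer*, Amer. J. Math. 73 (1951).
14. G. Ko, M.-S. Lee, S.-J. Son, *Global well-posedness for the multi-species Boltzmann equation with large amplitude initial data*, arXiv:2605.10138.
15. P.-L. Lions, *Compactness in Boltzmann's equation via Fourier integral operators and applications I*, J. Math. Kyoto Univ. 34 (1994).
16. T.-P. Liu, S.-H. Yu, *Boltzmann equation: micro-macro decompositions and positivity of shock profiles*, Comm. Math. Phys. 246 (2004).
17. G. Métivier, K. Zumbrun, *Existence and sharp localization in velocity of small-amplitude Boltzmann shocks*, Kinet. Relat. Models 2 (2009).
18. H. M. Mott-Smith, *The solution of the Boltzmann equation for a shock wave*, Phys. Rev. 82 (1951).
19. B. Nicolaenko, J. K. Thurber, *Weak shock and bifurcating solutions of the non-linear Boltzmann equation*, J. Mécanique 14 (1975).
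20. D. M. Oberlin, E. M. Stein, *Mapping properties of the Radon transform*, Indiana Univ. Math. J. 31 (1982).
21. A. Pogan, K. Zumbrun, *Center manifolds for a class of degenerate evolution equations and existence of small-amplitude kinetic shocks*, J. Differential Equations 264 (2018).
22. D. Wynter, *Shock profiles for the non-cutoff Boltzmann equation with hard potentials*, arXiv:2411.00971.
23. Y. Zhu, *Unconditional pointwise bounds for the hard-sphere Boltzmann equation in space dimension one*, arXiv:2612.02164.
24. K. Zumbrun, *Invariant manifolds for a class of degenerate evolution equations and structure of kinetic shock layers*, arXiv:1612.06489.
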